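\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\W}{\mathcal W}
\newcommand{\hq}{/\!/}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

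\title[Higher non-stable layers of the special linear tower]{Higher non-stable layers of the special linear tower and vector bundles on split quadrics over fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu and Yang showed that complex realization classifies the oriented vector bundles of rank $n-2$ on the split quadric $Q_{2n-1}$ over $\C$. We classify the oriented bundles of every rank $r$ on $Q_{2n-1}$ over every field $k$ containing $\Qbar$. The answer is a tensor product of the Milnor--Witt $K$-theory of $k$ with finite groups defined by the topology of $SU(r)$, and it is one case of a formula for the bigraded $\A^1$-homotopy groups of $BSL_r$. This formula is false over $\mathbb R$. In rank $n-2$ we nevertheless obtain the classification over every field of characteristic zero. We also identify the stabilization of the cross-stage morphisms of the special linear tower in all degrees.
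\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero and let $Q_{2n-1}$ be the split quadric $\sum_{i=1}^nx_iy_i=1$. It has the $\A^1$-homotopy type of $S^{n-1}\wedge\Gm^{\wedge n}$. Affine representability therefore identifies its oriented vector bundles of rank $r$ with a bigraded homotopy group \cite{AF14,AHW18}:
\begin{equation}\label{eq:vect}
\Vect^o_r(Q_{2n-1,k})\cong\pi_{n-1,n}(BSL_r)(k),
\qquad
\pi_{i,w}(Z)(k):=[S^i\wedge\Gm^{\wedge w},Z_k]_{\A^1}.
\end{equation}
Only the trivial bundle occurs when $r=1$ or $r\geq n$. Each step down from $r=n-1$ brings in one more non-stable layer of the tower $BSL_2\to BSL_3\to\cdots$.

Asok and Fasel \cite{AF14} settled the rank $n-1$. The answer is $\Z/(n-1)!$ for even $n$ and $\Z/(n-1)!\times_{\Z/2}W(k)$ for odd $n$. Liu and Yang \cite{LY} computed the two cross-stage morphisms that govern the next layers. For $k=\C$ and $n\geq5$ they proved that complex realization classifies the bundles of rank $n-2$. The Witt ring in the first answer shows that the dependence on $k$ is an essential part of the problem, and this part cannot be seen over $\C$. In this paper we determine it in all layers at once.

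\subsection*{Main results}

The answer has a topological and an arithmetic ingredient. Fix $r\geq2$. Let $U^\bullet$ be the cosimplicial resolution of $BSU(r)$ by the monad $Z\mapsto\Omega^\infty(\MU\wedge Z)$ on pointed spaces. Take $(2w-1)$-connected covers termwise and put
\begin{equation}\label{eq:Pi}
T_w:=\Tot\tau_{\geq2w}U^\bullet,\qquad \Pi_{i,w}:=\pi_{i+w}(T_w).
\end{equation}
The Hopf map induces operators $\eta:\Pi_{i,w}\to\Pi_{i,w+1}$ for $w\geq1$; see Section~\ref{sec:closed}. For any graded group $\Pi$ with such operators, set
\begin{equation}\label{eq:Phi}
\Phi_k(\Pi)_w:=\Pi_w\ \oplus\
\Bigl(\bigoplus_{j\geq1}K^{MW}_j(k)\otimes\Pi_{w+j}\Bigr)\Big/
\bigl\langle\,\eta a\otimes x-a\otimes\eta x\,\bigr\rangle ,
\end{equation}
where $a\in K^{MW}_{j+1}(k)$, $x\in\Pi_{w+j}$ and $j\geq1$ in the relations.

\medskip\noindent
\textbf{Theorem A.}
Let $k$ be a field containing $\Qbar$ and let $r\geq2$. For $i\geq2$ and $w>r$, the group $\Pi_{i,w}$ is finite and there is an isomorphism, natural in $k$,
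\[
\pi_{i,w}(BSL_r)(k)\cong\Phi_k(\Pi_{i,*})_w .
\]
If the homotopy groups of $BSL_r$ and of the $T_w$ are taken with coefficients in $\Z/N$, the same formula holds for all $i\geq4$ and all $w\geq0$.

\medskip
This combines Theorems~\ref{thm:closed} and~\ref{thm:kunneth}. There is no stable or metastable restriction on $i$. The first application is to quadrics.

\medskip\noindent
\textbf{Theorem B.}
Let $k$ be a field containing $\Qbar$ and let $2\leq r<n$. Then
\[
\Vect^o_r(Q_{2n-1,k})\cong\Phi_k(\Pi_{n-1,*})_n .
\]
This group has a natural decreasing filtration, finite if $k$ has finite cohomological dimension, with quotients $K^M_j(k)\otimes\Pi_{n-1,n+j}$ for $j\geq0$. The first coefficients are
\[
\Pi_{n-1,n}=\pi_{2n-2}(SU(r)),\qquad
\Pi_{n-1,n+1}=\pi_{2n-1}(SU(r)),\qquad
\Pi_{n-1,n+2}\subseteq\pi_{2n}(SU(r)).
\]
In particular, complex realization is a bijection in every rank when $k=\C$. If $k$ has cohomological dimension at most one, for instance if $k=\C(t)$, then
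\[
\Vect^o_r(Q_{2n-1,k})\cong\pi_{2n-2}(SU(r))\oplus\bigl(k^\times\otimes\pi_{2n-1}(SU(r))\bigr).
\]

\medskip
See Theorem~\ref{thm:quadric}. The hypothesis on $k$ cannot simply be dropped: some bundles of rank two on $Q_{17}$ are not defined over $\mathbb R$ (Remark~\ref{rem:real}). In the rank considered by Liu and Yang, however, we can treat all fields of characteristic zero.

\medskip\noindent
\textbf{Theorem C.}
Let $k$ be any field of characteristic zero and let $n\geq5$. There are natural exact sequences
\[
\begin{aligned}
0\to k^\times/(k^\times)^{\gcd(24,\,n-2)}\to{}&\Vect^o_{n-2}(Q_{2n-1,k})\to\Z/2\oplus\Z/(n-1)!\to0 &&(n\text{ even}),\\
0\to k^\times/(k^\times)^{\gcd(24,\,n+1)/2}\to{}&\Vect^o_{n-2}(Q_{2n-1,k})\to\Z/\bigl((n-1)!/2\bigr)\to0 &&(n\text{ odd}).
\end{aligned}
\]

\medskip
This is Theorem~\ref{thm:corank-two}. Its proof uses the cross-stage morphisms
\[
d_{n,j}:\pi^{\A^1}_{n+j}(\A^{n+1}\setminus0)\longrightarrow\pi^{\A^1}_{n+j-1}(\A^n\setminus0),
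\]
that is, the boundaries of the fibration $SL_{n+1}/SL_{n-1}\to SL_{n+1}/SL_n$. Theorems A and B of \cite{LY} concern $j=1$ and $j=2$. A short argument covers all degrees.

\medskip\noindent
\textbf{Theorem D.}
Let $k$ have characteristic zero, and let $n\geq2$ and $j\geq0$. Stabilization carries $d_{n,j}$ to multiplication by $\eta$ if $n$ is even and to zero if $n$ is odd. This determines $d_{n,j}$ for $j\leq n-3$.

\medskip
See Proposition~\ref{prop:cross}. For larger $j$, Corollary~\ref{cor:stiefel} describes $d_{n,j}$ in weights above $n+1$ over fields containing $\Qbar$.

\subsection*{Comparison over the complex numbers}

Asok and Fasel \cite{AF17} proved that the topological bundles of rank two on $Q_{11}$ are algebraic. Gant and Williams \cite{GW} compared motivic and classical homotopy groups of spheres and Stiefel varieties in the range of the Freudenthal theorem of \cite{ABH}.

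The closest work is that of Asok, Bachmann and Hopkins \cite{ABHsurvey}. They state that algebraic and topological bundles agree on smooth complex affine even cellular varieties, and that all homotopy classes of maps between spheres come from maps of complex affine quadrics. The proofs they outline rest on the solution, by Bachmann and Hopkins, of the Wilson space hypothesis of Hill and Hopkins. We take from them the strategy of resolving $BSL_r$ by Wilson spaces, and the case $k=\C$ of Theorem B should be seen as a companion to their results. Theorem~\ref{thm:even} below is the form of the Wilson space hypothesis that we need. We claim no novelty for its statement, and include a proof because \cite{ABHsurvey} uses it as a black box. The definition \eqref{eq:Pi} is the non-stable form of a construction of Levine \cite{Lev15} and of Gheorghe, Isaksen, Krause and Ricka \cite{GIKR}.

\subsection*{Dependence on the field}

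The main contribution of this paper is the passage to fields that are not algebraically closed. For the completed stable stems, a tensor product formula with Milnor--Witt $K$-theory is due to Bachmann, Burklund and Xu \cite{BBX}, and Theorem A is a non-stable counterpart of it. We prove the formula for each finite stage of the resolution, using a flatness property of $K^{MW}_*(k)$. Extension of scalars does not commute with totalization in general. What allows us to pass to the limit is the finiteness of the groups over $\Qbar$, which comes from topology.

\subsection*{Scope and organization}

We do not know whether Theorem A holds for every field of characteristic zero containing all roots of unity, as its stable analogue does \cite{BBX}. Over arbitrary fields of characteristic zero we treat only the rank $n-2$. The groups $\Pi_{i,w}$ include non-stable homotopy groups of $SU(r)$, so Theorems A and B reduce the problem to topology rather than to a closed numerical formula.

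Section~2 collects the results that we quote. Section~3 computes the motives of the terms of the resolution. Section~4 treats the field $\Qbar$ and Section~5 its extensions. Section~6 proves Theorems B, C and D.

\section{Preliminaries}

We fix notation and recall what is needed about slices, realization and monadic resolutions.

\subsection{Basic notation}

Put $k_0=\Qbar\subset\C$ and $X_m=\A^m\setminus0$. We work in the $\infty$-categories of motivic spaces and spectra, over $k_0$ in Sections~2 to~4. The notation $\pi_{i,w}$ of \eqref{eq:vect} is also used for spectra, so the topological degree is always $i+w$. We write $Z\hq G$ for a homotopy quotient.

For $i\geq2$ let $P^i=S^{i-1}\cup_Ne^i$ be the Moore space. Replacing $S^i$ by $P^i$ defines $\pi_{i,w}(Z;\Z/N)$. If $i\geq2$ and the groups $\pi_{i,w}(Z)$ and $\pi_{i+1,w}(Z)$ are torsion, the universal coefficient sequence gives
\begin{equation}\label{eq:colim}
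\pi_{i,w}(Z)\cong\colim_N\pi_{i+1,w}(Z;\Z/N).
\end{equation}

\subsection{Slices and motives}

Write $E\{q\}=\Sigma^{2q,q}E$. Connectivity of motivic spectra refers to the homotopy $t$-structure, so $\{q\}$ raises it by $q$. Let $f_q$ and $s_q$ be the effective covers and slices, and let $\Rea$ be complex realization. Motives with coefficients in a ring $F$ are $HF$-modules. We abbreviate $HF\{q\}$ to $F\{q\}$ and put $M(Z;F)=HF\wedge Z_+$. We use four facts.

\begin{enumerate}
\item[(S1)] The functors $f_q$ preserve connectivity. An effective $c$-connective spectrum is the $c$-fold suspension of a very effective one, so its realization is $c$-connective \cite[Proposition~4]{Bac17}.
\item[(S2)] One has $s_q\MGL\simeq\Z\{q\}\otimes\pi_{2q}\MU$, and $f_q\MGL$ is $q$-connective \cite{Hoy15,Spi10}.
\item[(S3)] For a prime field $F$ and $q\geq1$, the reduced motive of $K(\Z(q),2q)$ with coefficients in $F$ is a sum of objects $F\{a\}[j]$ with $a\geq q$ and $j\geq0$. This space realizes to $K(\Z,2q)$, and $H\Z$ realizes to $H\Z$, compatibly with fundamental classes \cite[\S3]{Voe10}, \cite{Lev14}.
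\item[(S4)] For a field $k$, the group $H^{a,b}(k,\Z)$ vanishes if $a>b$ or $b<0$. If $k\supset k_0$, then $H^{*,*}(k,\Z/\ell)=(K^M_*(k)/\ell)[\tau]$ with $\tau\in H^{0,1}$ \cite{Voe11}. Over $k_0$, realization sends $\tau$ to a unit.
\end{enumerate}

Call an $\MGL$-module \emph{even} if it is a sum of modules $\MGL\{q\}$ with $q\geq2$, finitely many for each $q$. Call a pointed space $Z$ \emph{even} if $\MGL\wedge Z$ is even. For an even module $E$, (S2) shows that $f_qE$ is $q$-connective and that $s_qE$ is a finite sum of copies of $\Z\{q\}$.

\subsection{Complex realization}

\begin{lemma}\label{lem:real}
Let $E$ be an even module and let $w\geq0$.
\begin{enumerate}
\item The natural map $\Rea\Omega^\infty E\to\Omega^\infty\Rea E$ is an equivalence.
\item The mapping spectrum $\map(\Gm^{\wedge w},E)$ is $w$-connective, and its realization map to $\tau_{\geq w}\Sigma^{-w}\Rea E$ is an equivalence modulo every $N\geq1$.
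\end{enumerate}
\end{lemma}

\begin{proof}
Realization preserves colimits and finite products. In a fiber sequence $Z'\to Z\to B$ with $B$ connected, one has $B\simeq*\hq\Omega B$ and $Z\simeq Z'\hq\Omega B$. Hence realization preserves such fiber sequences, and by induction it preserves connectivity of pointed spaces.

By (S3), the map in (1) is an equivalence for $\Z\{q\}$. By induction on $q$ it is one for $E/f_qE$. On both sides, the map induced by $E\to E/f_qE$ has $(q-1)$-connected fiber. Letting $q$ grow proves (1).

By (S1) and (S3), $\Rea f_wE$ has homotopy groups $\pi_{2q}\Rea s_qE$ in the degrees $2q\geq2w$ and no others. Thus $\Rea f_wE=\tau_{\geq2w}\Rea E$. Also $\map(\Gm^{\wedge w},E)=\map(\Gm^{\wedge w},f_wE)$, which is $w$-connective. For $q\geq w$ we have
\[
\pi_{i,w}(\Z/\ell\{q\})(k_0)=H^{2q-w-i,\,q-w}(k_0,\Z/\ell).
\]
By (S4) this vanishes unless $i=2q-w$, where realization is an isomorphism. So the map in (2) is an equivalence modulo $N$ on each slice of $f_wE$. Both slice towers converge by connectivity.
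\end{proof}

\subsection{Monadic resolutions}

Let $R^\bullet$ be the cosimplicial resolution of $BSL_r$ by the monad $Z\mapsto\Omega^\infty(\MGL\wedge Z)$ on pointed motivic spaces. Bachmann, Engelmann and Mattis \cite{BEM} prove that over an algebraically closed field this resolution converges for every connected, nilpotent, $2$-effective motivic space. The space $BSL_r$ is simply connected. It is $2$-effective, indeed weakly $S^{4,2}$-cellular in the sense of \cite{ABH}, because the cofiber of $BSL_{m-1}\to BSL_m$ is the Thom space of a bundle of rank $m\geq2$. Together with the classical convergence theorem \cite{BCM}, this gives
\begin{equation}\label{eq:conv}
BSL_r\simeq\Tot R^\bullet\ \text{ over }k_0,\qquad BSU(r)\simeq\Tot U^\bullet .
\end{equation}

If $-1$ is a sum of squares in $k$, the Chern classes give a rational equivalence from $BSL_r$ to $\prod_{j=2}^rK(\Z(j),2j)$ \cite[\S5]{AFH22}. Since motivic cohomology vanishes in negative weights,
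\begin{equation}\label{eq:torsion}
\pi_{i,w}(BSL_r)(k)\ \text{is a torsion group for }k\supset k_0,\ i\geq2,\ w>r.
\end{equation}

\section{The terms of the resolution}

Fix $n\geq2$ and put $\W_n=\Omega^\infty\MGL\{n\}$. The aim of this section is to show that $\W_n$ is even. A geometric model bounds the degrees of its motive from above, and the slice tower of $\MGL$ bounds them from below. Throughout, $F$ is a prime field.

\subsection{The upper bound}

For a smooth scheme $X$, let $h(X)$ be the presheaf whose value on $S$ is the groupoid of pairs $(Z,f)$, with $Z$ finite syntomic over $S$ and $f:Z\to X$. It is a commutative monoid under disjoint union. Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite[\S\S3.4, 4.1]{EHKSY} construct an equivalence of commutative monoids, natural in $X$,
\begin{equation}\label{eq:ehksy}
L_{\mathrm{mot}}\,h(X)^{\mathrm{gp}}\simeq\Omega^\infty(\MGL\wedge X_+).
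\end{equation}
We filter the resulting model of $\W_n$ by degree, in the way that one filters configuration-space models of loop spaces.

\begin{proposition}\label{prop:upper}
One has $H^{p,q}(\W_n,F)=0$ for $p>2q$.
\end{proposition}

\begin{proof}
The sequence $\Omega^\infty(\MGL\wedge X_{n+})\to\Omega^\infty(\MGL\wedge\A^n_+)\to\W_n$ is a fiber sequence with connected base. So $\W_n$ is the homotopy quotient of the second term by the first. By \eqref{eq:ehksy}, $\W_n\simeq L_{\mathrm{mot}}B^{\mathrm{gp}}$ with $B=h(\A^n)\hq h(X_n)$. Any pair $(Z,f)$ can be deformed linearly to one with $f$ constant and nonzero, and such a pair is trivial in $\pi_0B$. The singular construction on $B$ is therefore sectionwise connected, hence grouplike. It commutes with group completion, so $\W_n\simeq L_{\mathrm{mot}}B$.

Let $\mathcal B(S)$ be the following category. Its objects are those of $h(\A^n)(S)$. A morphism $(Z,f)\to(Z',f')$ is an open and closed immersion over $S\times\A^n$ whose complement is sent into $X_n$ by $f'$. The groupoid of chains of $m$ composable morphisms is $h(\A^n)(S)\times h(X_n)(S)^m$. Thus $B(S)$ is the classifying space of $\mathcal B(S)$.

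Let $h_d\subset h(\A^n)$ be the part of degree $d$. Let $h'_d\subset h_d$ be the substack on which $f^{-1}(X_n)\to S$ is surjective. It is open, because $Z\to S$ is an open map. Let $B_d$ be the classifying space of the full subcategory of objects of degree at most $d$. Let $B'_d$ be that of the objects which, on each component of $S$, have degree less than $d$ or lie in $h'_d$.

Suppose that $S$ is henselian local. Then $Z$ is a disjoint union of local schemes. Let $Z^0$ be the union of those whose closed point is sent to the origin. Every morphism restricts to an isomorphism on $Z^0$, and $Z^0\to Z$ is a natural transformation. Write $\mathcal E_d$ for the groupoid of pairs of degree $d$ with $Z=Z^0$. It follows that
\[
B_d(S)\simeq\coprod_{e\leq d}\mathcal E_e,\qquad
B_{d-1}(S)\simeq B'_d(S)\simeq\coprod_{e<d}\mathcal E_e,\qquad
h_d(S)=h'_d(S)\sqcup\mathcal E_d .
\]
So the natural maps $B_d/B_{d-1}\to B_d/B'_d\leftarrow h_d/h'_d$ are Nisnevich-local equivalences.

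Now $h_d=[J/GL_d]$, where $J$ is the scheme of syntomic algebra structures on $\mathcal O^d$ together with $n$ elements of the algebra. This scheme is smooth, because deformations of affine local complete intersections are unobstructed. Likewise $h'_d=[J'/GL_d]$ with $J'\subset J$ open. Fix $q$, and let $O$ be the variety of $d\times e$ matrices of rank $d$, with $e>d+q$. Its complement in the space of all matrices has codimension greater than $q$. Hence multiplying the terms $J\times GL_d^m$ of the Borel construction by $O$ does not change their motivic cohomology of weight $q$. As $GL_d$-torsors are Zariski-locally trivial, the pair $(h_d,h'_d)$ has the same cohomology in weight $q$ as the smooth scheme $(J\times O)/GL_d$ and its open subscheme $(J'\times O)/GL_d$.

For smooth schemes $H^{p,q}$ vanishes when $p>2q$, and Chow groups surject onto those of an open subscheme. Therefore $H^{p,q}(B_d,B_{d-1};F)=0$ for $p>2q$. By induction $H^{p,q}(B_d,F)=0$ for $p>2q$, and the maps $H^{2q,q}(B_d,F)\to H^{2q,q}(B_{d-1},F)$ are onto. The Milnor sequence for $B=\colim_dB_d$ completes the proof.
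\end{proof}

\subsection{The lower bound}

In this subsection $M(Z)$ means $M(Z;F)$. Call a motive \emph{$q$-small} if it is $q$-effective and $q$-connective. Call an effective motive $M$ \emph{proper} if, for all $q\geq0$, the cover $f_qM$ is $q$-connective and $s_qM$ is a sum of objects $F\{q\}[j]$ with $j\geq0$.

The localizing subcategory generated by $F\{q\}$ is the derived category of $F$. Hence proper motives are closed under extensions. They are also closed under sums and under $\{a\}[j]$ for $a,j\geq0$. Finally, $M$ is proper if for every $q$ it maps to a proper motive with $q$-small fiber.

\begin{lemma}\label{lem:principal}
Let $G$ be a finite product of copies of $K(\Z(c),2c)$, with $c\geq1$, acting on a space $Z$. Then $M(Z)\to M(Z\hq G)$ has $c$-small fiber. If $M(Z\hq G)$ is proper, so is $M(Z)$.
\end{lemma}

\begin{proof}
Put $A=M(G)$, an augmented algebra with $M(Z\hq G)=M(Z)\otimes_AF$. By (S3), $A$ is proper and its augmentation ideal $I$ is $c$-small. The fiber in question is $M(Z)\otimes_AI$, which is $c$-small by the bar construction.

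We construct left $A$-modules $A_q$ with underlying motive $f_qA$, starting from $A_0=A$. The map $A_q\to F\otimes_AA_q$ has $(q+1)$-effective fiber $I\otimes_AA_q$, so it is an equivalence on $s_q$. Composing with the projection to the $q$-th slice gives an $A$-linear map $A_q\to s_qA$, where $A$ acts on the target through $F$. Let $A_{q+1}$ be its fiber.

The motive $M(Z)\otimes_AA_q$ is $q$-small. The cofiber of its map to $M(Z)$ is a finite extension of the motives
\[
M(Z)\otimes_As_aA\simeq M(Z\hq G)\otimes s_aA,\qquad a<q.
\]
These are proper if $M(Z\hq G)$ is.
\end{proof}

\begin{proposition}\label{prop:field}
For every $q\geq0$, the motive $f_qM(\W_n)$ is $q$-connective and $s_qM(\W_n)$ is a sum of copies of $F\{q\}$.
\end{proposition}

\begin{proof}
Put $E=\MGL\{n\}$, $M=M(\W_n)$ and $Z_q=\Omega^\infty(E/f_qE)$. Then $Z_n=*$ and $Z_q=Z_{q+1}\hq\Omega^\infty s_qE$. By Lemma~\ref{lem:principal}, each $M(Z_q)$ is proper, and $M(Z_{q+1})\to M(Z_q)$ has $q$-small fiber.

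Let $D_q$ be the fiber of $M\to M(Z_q)$. It is $q$-connective, because $\W_n\to Z_q$ has $(q-1)$-connected fiber. For $q'>q$ the cofiber of $D_{q'}\to D_q$ is $q$-effective. Hence $D_q/f_qD_q\simeq D_{q'}/f_qD_{q'}$, which is $q'$-connective by (S1). As $q'$ is arbitrary, this motive vanishes. So $D_q$ is $q$-small, and $M$ is proper.

Suppose that some slice $s_qM$ has a summand $F\{q\}[j]$ with $j>0$, and take $q$ minimal. The obstruction to extending the projection $s_qM\to F\{q\}[j]$ over $M/f_{q+1}M$ lies in $[M/f_qM,F\{q\}[j+1]]$. This group vanishes by (S4), since $M/f_qM$ is a finite extension of sums of motives $F\{a\}$. There are no nonzero maps from a $(q+1)$-effective motive to a shift of $F\{q\}$. The extension therefore gives a nonzero class in $H^{2q+j,q}(\W_n,F)$, contradicting Proposition~\ref{prop:upper}.
\end{proof}

\subsection{Evenness}

\begin{lemma}\label{lem:lift}
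Let $M$ be the reduced integral motive of a pointed space $Z$. Suppose that for every $q\geq0$ the cover $f_qM$ is $q$-connective and $s_qM$ is a finite sum of copies of $\Z\{q\}$, empty for $q<2$. Then $Z$ is even.
\end{lemma}

\begin{proof}
For an $\MGL$-module $L$, put $\overline L=H\Z\wedge_{\MGL}L$. The fiber of $\MGL\to H\Z$ is $1$-connective. So a connective module $L$ has the same connectivity and the same lowest homotopy sheaves as $\overline L$.

Start with $L_2=\MGL\wedge Z$, for which $\overline L_2=f_2M$. Given a connective $L_q$ with $\overline L_q\simeq f_qM$, we have $\pi_{q,q}(L_q)\cong\pi_{q,q}(s_qM)$. Lifting a basis gives a map to $L_q$ from a finite sum of copies of $\MGL\{q\}$. Its cofiber $L_{q+1}$ satisfies $\overline L_{q+1}\simeq f_{q+1}M$. Since $L_q$ is $q$-connective, $\colim_qL_q=0$. Thus $L_2$ is obtained by successively attaching cells $\MGL\{q\}$. The attaching maps lie in $\pi_{q-1,q}$ of an even module, which vanishes by Lemma~\ref{lem:real}(2).
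\end{proof}

\begin{theorem}\label{thm:even}
The space $\Omega^\infty E$ is even for every even module $E$. Every term of $R^\bullet$ has this form.
\end{theorem}

\begin{proof}
Let $M$ be the reduced integral motive of $\W_n$. It is the fiber of $M\otimes\Q\to M\otimes\Q/\Z$, and the last motive is built from the $M\otimes\Z/\ell$ by extensions and filtered colimits. Proposition~\ref{prop:field} now shows that $f_qM$ is $(q-1)$-connective. It also shows that $s_qM\simeq C_q\otimes\Z\{q\}$ for a complex of abelian groups $C_q$ such that $C_q\otimes^LF$ lies in degree zero for all $F$. So $H_0C_q$ is torsion-free, $H_{-1}C_q$ is divisible, and the other homology groups vanish.

Realize the slice tower of $M$. It converges by (S1), and its $q$-th layer has homology only in degrees $2q-1$ and $2q$. There is no room for differentials, so
\[
H_0C_q=\widetilde H_{2q}(\Rea\W_n),\qquad H_{-1}C_q=\widetilde H_{2q-1}(\Rea\W_n).
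\]
By Lemma~\ref{lem:real}(1), $\Rea\W_n\simeq\Omega^\infty\Sigma^{2n}\MU$, which is $3$-connected and of finite type. Hence $C_q$ is a free abelian group of finite rank, zero for $q<2$. As an extension of $s_qM$ by $f_{q+1}M$, the cover $f_qM$ is $q$-connective. Lemma~\ref{lem:lift} shows that $\W_n$ is even. In general $\Omega^\infty E$ is a filtered colimit of finite products of spaces $\W_n$, and is even by the K\"unneth formula.

It remains to see that $BSL_r$ is even. The motive of $BGL_r$ is the sum of the Tate motives dual to the monomials in $c_1,\dots,c_r$. By the Gysin triangle of the determinant bundle, $M(BSL_r;\Z)$ is the fiber of $c_1:M(BGL_r;\Z)\to M(BGL_r;\Z)\{1\}$. This is the sum dual to the monomials in $c_2,\dots,c_r$, so Lemma~\ref{lem:lift} applies.
\end{proof}

\section{The layers over the algebraic numbers}\label{sec:closed}

We first study the topological groups $\Pi_{i,w}$, and then identify them with the motivic groups over $k_0$.

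\subsection{The topological groups}

Each $U^m$ is $3$-connected. Its homotopy groups are finitely generated, free, and concentrated in even degrees, by Theorem~\ref{thm:even} and Lemma~\ref{lem:real}(1). Write $E_2^{s,2q}=\pi^s\pi_{2q}U^\bullet$, with the value zero for $s<0$. By \eqref{eq:conv}, $T_0=BSU(r)$.

\begin{proposition}\label{prop:top}
For $p\geq2$ the group $\pi_pT_w$ is finitely generated, and it is finite if $w>r$. For $p>2r$, the map $\pi_pT_w\to\pi_pBSU(r)$ is bijective if $p\geq2w-2$ and injective if $p=2w-3$.
\end{proposition}

\begin{proof}
The fiber sequence $T_{q+1}\to T_q\to\Tot K(\pi_{2q}U^\bullet,2q)$ gives a long exact sequence containing
\begin{equation}\label{eq:les}
E_2^{2q-p-1,2q}\longrightarrow\pi_pT_{q+1}\longrightarrow\pi_pT_q\longrightarrow E_2^{2q-p,2q}.
\end{equation}
Finite generation follows by induction on $q$.

The monad preserves rational equivalences of simply connected spaces. The rationalization of $BSU(r)$ is a product of Eilenberg--Mac Lane spaces, hence the infinite loop space of an $\MU$-module. Its resolution therefore has an extra codegeneracy. So $E_2^{s,2q}$ is finite for $s>0$, and $\pi_{2q}BSU(r)\to E_2^{0,2q}$ is a rational isomorphism. By induction using \eqref{eq:les}, $\pi_pT_w\otimes\Q$ equals $\pi_pBSU(r)\otimes\Q$ for $p\geq2w$ and vanishes for $p<2w$. In particular $\pi_pT_w$ is finite for $w>r$.

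The group $E_2^{0,2q}$ is torsion-free, so it vanishes for $q>r$. Let $p>2r$. By \eqref{eq:les}, the map $\pi_pT_{q+1}\to\pi_pT_q$ is bijective for $p\geq2q$ and injective for $p=2q-1$. Composing these maps for $q<w$ proves the last assertion.
\end{proof}

We now define $\eta$. Let $w\geq1$. The space $\Omega^{w+2}\tau_{\geq2w+2}U^m$ is the fiber of a map from $\Omega^{w+2}U^m$ to a $(w-2)$-truncated space. So any pointed map from a $(w-2)$-connected space to $\Omega^{w+2}U^m$ has a contractible space of lifts to it. In particular, precomposition with the Hopf map $S^{w+2}\to S^{w+1}$ lifts canonically to
\[
\Omega^{w+1}\tau_{\geq2w}U^\bullet\longrightarrow\Omega^{w+2}\tau_{\geq2w+2}U^\bullet .
\]
Totalization gives $\eta:\Pi_{i,w}\to\Pi_{i,w+1}$, and likewise with coefficients for $i\geq3$.

\subsection{The comparison}

\begin{theorem}\label{thm:closed}
Complex realization lifts to isomorphisms
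\[
\begin{aligned}
\pi_{i,w}(BSL_r;\Z/N)(k_0)&\cong\pi_{i+w}(T_w;\Z/N)&&(i\geq3,\ w\geq0),\\
\pi_{i,w}(BSL_r)(k_0)&\cong\Pi_{i,w}&&(i\geq2,\ w>r).
\end{aligned}
\]
They commute with $\eta$, and all these groups are finite.
\end{theorem}

\begin{proof}
Realization intertwines the left adjoints $\MGL\wedge-$ and $\MU\wedge-$. It therefore induces a coaugmented cosimplicial map $\Rea R^\bullet\to U^\bullet$. To obtain it coherently, form the monadic resolution for the relative adjunction between the cocartesian fibrations over $\Delta^1$ classified by the two realization functors \cite[\S7.3.2]{HA}. This map is an equivalence, by Theorem~\ref{thm:even}, Lemma~\ref{lem:real}(1) and induction on the cosimplicial degree.

By Lemma~\ref{lem:real}(2), the spaces $\Map_*(\Gm^{\wedge w},R^m)$ are $(w-1)$-connected. So realization lifts uniquely to a cosimplicial map
\begin{equation}\label{eq:compare}
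\Map_*(\Gm^{\wedge w},R^\bullet)\longrightarrow\Omega^w\tau_{\geq2w}U^\bullet .
\end{equation}
In each degree this is $\Omega^\infty$ of a map of spectra that is an equivalence modulo $N$. Hence \eqref{eq:compare} becomes an equivalence after applying $\Map_*(P^2,-)$. Totalizing and using \eqref{eq:conv} gives the first isomorphism. The second follows from \eqref{eq:colim}, which applies on the left by \eqref{eq:torsion} and on the right by Proposition~\ref{prop:top}. That proposition also gives finiteness.

The motivic Hopf map $S^1\wedge\Gm^{\wedge(w+1)}\to S^1\wedge\Gm^{\wedge w}$ realizes to the classical one. The space $\Omega\Map_*(\Gm^{\wedge w},R^m)$ is $(w-2)$-connected. The uniqueness of lifts used to define $\eta$ therefore shows that the loops of the maps \eqref{eq:compare} commute with $\eta$.
\end{proof}

\begin{remark}
The range of bijectivity in Proposition~\ref{prop:top} is sharp. For $r\geq3$, the sheaf $\pi^{\A^1}_{r-1}(BSL_r)$ is the Quillen $K$-theory sheaf $\mathbf K^Q_{r-1}$, so $\Pi_{r-1,r+2}=0$. Here $p=2w-3=2r+1$, and $\pi_{2r+1}BSU(r)=\Z/r!$.
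\end{remark}

\section{Extension of the ground field}

In this section $k$ contains $k_0$. We show that $\Phi_k$ is exact, prove the formula of Theorem A for the finite stages of the resolution, and pass to the limit.

\subsection{Flatness of Milnor--Witt K-theory}

Put $\Lambda=\Z[\eta]/(2\eta)$, with $\eta$ in degree one. Since $-1$ is a square in $k$, the hyperbolic form equals $2$. So $K^{MW}_*(k)$ is a graded $\Lambda$-module, with $K^{MW}_j(k)$ in degree $-j$.

\begin{lemma}\label{lem:flat}
On graded $\Lambda$-modules that are torsion as abelian groups, the functor $\Phi_k(-)_w$ is exact. If $\Pi$ is concentrated in degree $w+j$ with $j\geq0$, then $\Phi_k(\Pi)_w=K^M_j(k)\otimes\Pi_{w+j}$. If $k$ has cohomological dimension at most $d$, then $\Phi_k(\Pi)_w$ depends only on the subquotient of $\Pi$ in degrees $w,\dots,w+d$.
\end{lemma}

\begin{proof}
The second assertion holds because $K^{MW}_*/\eta=K^M_*$. For the others we may assume that $k$ has cohomological dimension at most $d$, since $\Phi_k$ commutes with filtered colimits of fields. Let $I\subset W(k)$ be the fundamental ideal. Recall from \cite{Mor04,OVV} that
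\[
K^{MW}_j(k)=K^M_j(k)\times_{I^j/I^{j+1}}I^j,\qquad I^j/I^{j+1}=K^M_j(k)/2,
\]
and that $\eta$ acts through the inclusions $I^{j+1}\subset I^j$. For $j>d$ we have $I^j=0$, and $K^{MW}_j(k)=K^M_j(k)$ is divisible. This gives the third assertion.

For $j\geq1$, the torsion subgroup $D_j$ of $K^M_j(k)$ is a quotient of $H^{j-1,j}(k,\Q/\Z)$. By the norm residue theorem, and because $k$ contains all roots of unity, this group is isomorphic to $K^M_{j-1}(k)\otimes\Q/\Z$. So $D_j$ is divisible. We may thus view $\bigoplus_jD_j$ as a submodule of $K^{MW}_*(k)$ killed by $\eta$. Let $\overline K$ be the quotient. Divisible groups have zero tensor product with torsion groups, so
\[
\Phi_k(\Pi)_w=\Pi_w\oplus(\overline K\otimes_\Lambda\Pi_{>w})_w .
\]
It suffices to show that $\overline K$ is flat over $\Lambda$.

Put $L_0=\Z$ and $L_j=K^M_j(k)/D_j$. These groups are torsion-free. For $j\geq0$, let $\overline K^{(j)}$ be the submodule generated by the $\overline K_a$ with $a\geq j$. Then $\overline K^{(0)}=\overline K$. The quotient $\overline K^{(j)}/\overline K^{(j+1)}$ is $L_j$ in index $j$, and is $I^j/I^{j+1}=L_j/2$ in every lower index. It is therefore a shift of $\Lambda\otimes L_j$, which is flat. Finally $\overline K^{(d+1)}$ is a module over $\Lambda\otimes\Q=\Q$, and is flat as well.
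\end{proof}

\subsection{The finite stages}

Morel \cite[Corollary~6.43]{Mor12} identifies $[S^2\wedge\Gm^{\wedge w},S^2\wedge\Gm^{\wedge(w+j)}]_{\A^1}$ with $K^{MW}_j(k)$ when $w+j\geq1$, and composition with the product. Let $Z$ be a pointed space over $k_0$ and let $i\geq4$, so that $P^i$ is a double suspension. Base change and precomposition then define a natural homomorphism
\[
\kappa:\Phi_k\bigl(\pi_{i,*}(Z;\Z/N)(k_0)\bigr)_w\longrightarrow\pi_{i,w}(Z;\Z/N)(k),\qquad w\geq0.
\]
The same construction applies to integral homotopy groups for $i\geq2$, and to spectra in all degrees. It is determined by precomposition with $\eta$ and with the symbols $[u]:S^0\to\Gm$, and these exist after a single suspension.

Put $Y_s=\Tot_sR^\bullet$.

\begin{lemma}\label{lem:stage}
For $Z=Y_s$, the map $\kappa$ is bijective for all $i\geq4$ and $w\geq0$. The groups $\pi_{i,w}(Y_s;\Z/N)(k_0)$ are finite.
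\end{lemma}

\begin{proof}
For the spectrum $\Z/\ell\{a\}$ we have $\pi_{i,w}(k)=H^{2a-i-w,\,a-w}(k,\Z/\ell)$. By (S4) this is zero if $i<a$, and is $\tau^{i-a}K^M_{2a-i-w}(k)/\ell$ if $i\geq a$. Over $k_0$ it is finite and concentrated in weight $2a-i$. So $\kappa$ is bijective for this spectrum.

Let $E$ be an even module. By Lemma~\ref{lem:flat} and the five lemma, $\kappa$ is bijective for $(E/f_qE)/N$. In any fixed degree $i$, this spectrum has the same homotopy as $E/N$ once $q$ is large. By Theorem~\ref{thm:even}, both assertions therefore hold for each $R^s$.

For $s\geq1$ there is a fiber sequence $\Omega^sG^s\to Y_s\to Y_{s-1}$, where $G^s$ is the total fiber of the codegeneracies on $R^s$. The homotopy groups of $G^s$ are the normalized parts of those of $R^s$. They are split off by a universal idempotent in the cosimplicial operators, so both assertions hold for $G^s$.

Now use induction on $s$, Lemma~\ref{lem:flat} and the five lemma. The boundary maps are induced by $\Omega Y_{s-1}\to\Omega^sG^s$. They commute with $\eta$ and with symbols, since $P^{i-1}$ is a suspension. The lowest group involved is $\pi_{i-1+s,w}(G^s;\Z/N)$, and $i-1+s\geq4$.
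\end{proof}

\subsection{Passage to the limit}

Call a tower \emph{pro-constant} if it is isomorphic to a constant tower as a pro-object. Such towers are closed under finite limits.

\begin{lemma}\label{lem:limit}
Let $S$ be a smooth variety, and let $\{Z_s\}$ be a tower of simply connected pointed sheaves of spaces on its small Nisnevich site. If every tower $\{\pi_jZ_s\}_s$ is pro-constant, then each map $\pi_j(\lim_sZ_s)\to\{\pi_jZ_s\}_s$ is a pro-isomorphism.
\end{lemma}

\begin{proof}
The functorial fiber sequences $\tau_{\leq m}Z_s\to\tau_{\leq m-1}Z_s\to K(\pi_mZ_s,m+1)$ show by induction that $\{\tau_{\leq m}Z_s\}_s$ is pro-constant. So the conclusion holds for this tower. The fiber of $\lim_sZ_s\to\lim_s\tau_{\leq m}Z_s$ is the limit of a tower of $m$-connected sheaves. The Nisnevich homotopy dimension is at most $\dim S$, so the spaces of sections of this fiber are $(m-\dim S-1)$-connected. Take $m$ large.
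\end{proof}

\begin{theorem}\label{thm:kunneth}
Let $k\supset k_0$ and $Z=BSL_r$. With coefficients in $\Z/N$, the map $\kappa$ is bijective for $i\geq4$ and $w\geq0$. With integral coefficients it is bijective for $i\geq2$ and $w>r$.
\end{theorem}

\begin{proof}
Both sides commute with filtered colimits of fields. So we may assume that $k$ is the function field of a smooth $k_0$-variety $S$, of dimension $d$ say. For $i\geq4$ write
\[
\Gamma_{i,v}=\pi_{i,v}(BSL_r;\Z/N)(k_0),\qquad \Gamma^s_{i,v}=\pi_{i,v}(Y_s;\Z/N)(k_0).
\]
The groups $\Gamma^s_{i,v}$ are finite, so \eqref{eq:conv} and the Milnor sequence give $\Gamma_{i,v}=\lim_s\Gamma^s_{i,v}$. This limit is finite by Theorem~\ref{thm:closed}. It therefore injects into $\Gamma^s_{i,v}$ for large $s$, with image the stable image of the tower. Thus $\Gamma_{i,v}\to\{\Gamma^s_{i,v}\}_s$ is a pro-isomorphism.

Let $L$ have transcendence degree at most $d$ over $k_0$. By Lemma~\ref{lem:flat}, the functor $\Phi_L(-)_w$ is exact and involves only the weights $w,\dots,w+d$. By Lemma~\ref{lem:stage}, the map
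\begin{equation}\label{eq:pro}
\Phi_L(\Gamma_{i,*})_w\longrightarrow\{\Phi_L(\Gamma^s_{i,*})_w\}_s\cong\{\pi_{i,w}(Y_s;\Z/N)(L)\}_s
\end{equation}
is then a pro-isomorphism. Moreover, the transition maps that annihilate its kernel and cokernel can be chosen independently of $L$.

Let $Z_s$ be the simply connected cover of the internal mapping space from $P^2\wedge\Gm^{\wedge w}$ to $Y_s$. For $i\geq4$, the sheaf $\pi_{i-2}Z_s$ is strictly $\A^1$-invariant. Its value on a field $L$ is $\pi_{i,w}(Y_s;\Z/N)(L)$, and the value of its contraction is the corresponding group in weight $w+1$. On the small site of $S$ it is the kernel of the first differential in its Rost--Schmid complex \cite[Chapters~5 and~6]{Mor12}. The source and target of this differential are sums of the groups just named, over the points of codimension zero and one. Since \eqref{eq:pro} is uniform in $L$, they form pro-constant towers of sheaves. So the kernels do as well.

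By \eqref{eq:conv}, $\Omega^2\lim_sZ_s$ is the internal mapping space from $P^4\wedge\Gm^{\wedge w}$ to $BSL_r$. Apply Lemma~\ref{lem:limit} and take the stalk at the generic point of $S$. We find that
\[
\pi_{i,w}(BSL_r;\Z/N)(k)\longrightarrow\{\pi_{i,w}(Y_s;\Z/N)(k)\}_s
\]
is a pro-isomorphism. Its composite with $\kappa$ is \eqref{eq:pro}, so $\kappa$ is bijective.

The integral statement for $i\geq3$ follows from \eqref{eq:colim} and \eqref{eq:torsion}. For $i=2$, recall that $\pi^{\A^1}_2(BSL_r)$ is $\mathbf K^M_2$ if $r\geq3$ and $\mathbf K^{MW}_2$ if $r=2$ \cite{Mor12}. In the first case both sides vanish. In the second, $\kappa$ is the map
\[
(1,\eta):\Z/2\oplus K^{MW}_1(k)/2\longrightarrow W(k).
\]
It is bijective, because $2=0$ in $W(k)$ and $\eta$ identifies $K^{MW}_1(k)/2$ with $I$.
\end{proof}

Theorems~\ref{thm:closed} and~\ref{thm:kunneth} prove Theorem A. Taking $d=0$ in Lemma~\ref{lem:flat} shows that the groups in these theorems are the same over $\C$ as over $k_0$.

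\begin{corollary}\label{cor:stiefel}
Let $V=SL_m/SL_r$ with $1\leq r<m<w$, and let $i\geq2$. Then
\[
\pi_{i,w}(V)(k)\cong\Phi_k\bigl(\pi_{i,*}(V)(k_0)\bigr)_w .
\]
If $i\geq w-2$ and $i+w>2m$, realization identifies $\pi_{i,w}(V)(k_0)$ with $\pi_{i+w}(SU(m)/SU(r))$.
\end{corollary}

\begin{proof}
Apply the five lemma to the sequence of $V\to BSL_r\to BSL_m$, using Lemma~\ref{lem:flat}, Proposition~\ref{prop:top} and the two theorems.
\end{proof}

The case $r=m-1$ covers $X_m$. By naturality of $\kappa$, in weights $w>n+1$ the morphism $d_{n,j}$ with $n+j\geq3$ is obtained by applying $\Phi_k$ to its value over $k_0$. Where the second assertion applies to both spheres, that value is the boundary of the classical two-frame Stiefel fibration.

\section{Applications}

We deduce Theorem B, and then turn to arbitrary fields of characteristic zero.

\subsection{Vector bundles of every rank}

\begin{theorem}\label{thm:quadric}
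The assertions of Theorem B hold.
\end{theorem}

\begin{proof}
The formula follows from \eqref{eq:vect} and Theorem A, with $i=n-1$ and $w=n$. Filter $\Pi_{n-1,*}$ by its submodules of weight at least $n+j$. By Lemma~\ref{lem:flat}, applying $\Phi_k(-)_n$ gives a filtration with the stated quotients, which is finite when $k$ has finite cohomological dimension. The first three coefficients are identified by Proposition~\ref{prop:top}, with $(p,w)$ equal to $(2n-1,n)$, $(2n,n+1)$ and $(2n+1,n+2)$. If $k$ has cohomological dimension at most one, only the terms $j=0,1$ remain, and the first is a direct summand by \eqref{eq:Phi}. For $k=\C$ only the term $j=0$ remains, and the identification is complex realization.
\end{proof}

\begin{remark}\label{rem:real}
The formula makes $\pi_{2n-2}(SU(r))$ a direct summand of $\Vect^o_r(Q_{2n-1,k})$, so that every topological bundle is defined over $k$. This fails for $k\subset\mathbb R$. Let $\xi$ be an oriented bundle of rank two on $Q_{17}$ defined over $\mathbb R$, and let $c$ be complex conjugation. Topologically $c^*\xi\cong\overline\xi\cong\xi$, because conjugation is an inner automorphism of $SU(2)$. But $c$ has degree $-1$ on $Q_{17}(\C)\simeq\C^9\setminus0$. So the class of $\xi$ in $\pi_{16}(S^3)$ is killed by $2$. This group is $\Z/6$ \cite{Toda}. Hence four of the six bundles of rank two over $\C$ are not defined over $\mathbb R$.
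\end{remark}

\subsection{The cross-stage morphisms}

From now on $k$ is any field of characteristic zero. Let $\partial:\Omega X_{n+1}\to X_n$ be the connecting map of $X_n\to SL_{n+1}/SL_{n-1}\to X_{n+1}$, which induces all the $d_{n,j}$. Use the sphere coordinates of \cite[Lemma~3.5]{AF14}. That lemma says that $d_{n,0}:\mathbf K^{MW}_{n+1}\to\mathbf K^{MW}_n$ is $\eta$ for even $n$ and zero for odd $n$. We also use the Freudenthal theorem \cite[Theorem~6.3.3]{ABH}, in the form that stabilization is bijective on $\pi^{\A^1}_i(X_m)$ for $m\geq3$ and $i\leq2m-4$. The following proof adapts a classical argument for sphere bundles.

\begin{proposition}\label{prop:cross}
Let $n\geq2$. The stabilization of $\Sigma\partial$ is the evaluation map $\Sigma\Omega X_{n+1}\to X_{n+1}$ followed by $\eta$ if $n$ is even, and is zero if $n$ is odd. Consequently Theorem D holds.
\end{proposition}

\begin{proof}
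Put $B=SL_{n+1}/SL_n$ and $\xi=SL_{n+1}\times^{SL_n}\A^n$. Up to $\A^1$-equivalence, the fibration is the complement $\xi^\times\to B$ of the zero section. Pull the sequence $*\to\xi^\times\to B$ back along $*\to B$, which gives $\Omega B\to X_n\to*$. Taking cofibers of the maps to the last terms gives
\[
\iota\circ\Sigma\partial\simeq z\circ\mathrm{ev}:\Sigma\Omega B\longrightarrow\mathrm{Th}(\xi).
\]
Here $\iota:\Sigma X_n\to\mathrm{Th}(\xi)$ is the inclusion of a fiber and $z$ is the zero section. Since $\xi\oplus\mathcal O$ is trivial, $\iota$ has a stable retraction $\rho$. So stably $\Sigma\partial\simeq(\rho z)\circ\mathrm{ev}$, where $\rho z$ is a stable map $X_{n+1}\to\Sigma X_n$, that is, an element of $K^{MW}_{-1}(k)$. Evaluating on the fundamental class identifies it with $d_{n,0}$. Finally, the target of $d_{n,j}$ is stable when $n+j-1\leq2n-4$.
\end{proof}

\subsection{Corank two over an arbitrary field}

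We need the first stable stem, computed by R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite[Theorem~1.1 and Remark~5.8]{RSO}; see also \cite{LY}. Write $k^\times/m$ for $k^\times/(k^\times)^m$. In our indexing,
\[
\pi^s_{1,2}=\Z/24\cdot\nu,\qquad
\pi^s_{1,1}=(k^\times/24)\cdot\nu\ \oplus\ \Z/2\cdot\eta\eta_{\mathrm{top}} .
\]
The group $\pi^s_{1,0}$ is generated by $\eta_{\mathrm{top}}$ and the classes $[u]\eta\eta_{\mathrm{top}}$ and $[u][v]\nu$. One has $\eta\nu=0$ and $\eta^2\eta_{\mathrm{top}}=12\nu$.

\begin{theorem}\label{thm:corank-two}
Let $n\geq5$. The group $\pi_{2n-1}(SU(n-2))$ is cyclic, of order $m$ say, and for every field $k$ of characteristic zero there is a natural exact sequence
\[
0\longrightarrow k^\times/m\longrightarrow\Vect^o_{n-2}(Q_{2n-1,k})\longrightarrow\pi_{2n-2}(SU(n-2))\longrightarrow0 .
\]
\end{theorem}

\begin{proof}
Put $V'=SL_n/SL_{n-2}$ and $V=SL_{n+1}/SL_{n-2}$, and write $G_w=\pi_{n-1,w}(V)(k)$. The fiber sequence $V'\to V\to X_{n+1}$ gives
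\[
G_w=\pi_{n-1,w}(V')(k)\big/K^{MW}_{n+1-w}(k)\cdot\theta ,
\]
where $\theta\in\pi_{n-1,n+1}(V')(\Q)$ is the boundary of the fundamental class. Since $n\geq5$, the sheaves $\pi^{\A^1}_n(X_n)$ and $\pi^{\A^1}_{n-1}(X_{n-1})$ are stable. So the fiber sequence $X_{n-1}\to V'\to X_n$ gives an exact sequence
\begin{equation}\label{eq:Vprime}
\pi^s_{1,w-n}\longrightarrow\pi^s_{1,w-n+1}\longrightarrow\pi_{n-1,w}(V')(k)\longrightarrow K^{MW}_{n-w}(k)\longrightarrow K^{MW}_{n-w-1}(k).
\end{equation}
By Proposition~\ref{prop:cross}, the two outer maps are $\eta$ for odd $n$ and zero for even $n$. We claim that there are an integer $m$ and a group $C$ of rank one, both independent of $k$, with
\begin{equation}\label{eq:G}
G_{n+1}=\Z/m,\qquad 0\longrightarrow k^\times/m\longrightarrow G_n\longrightarrow C\longrightarrow0 .
\end{equation}

Suppose that $n$ is odd. The cokernels of $\eta$ in $\pi^s_{1,2}$ and $\pi^s_{1,1}$ are $\Z/12$ and $k^\times/12$. Multiplication by $\eta$ is injective on $K^{MW}_{-1}(k)$, and its kernel on $GW(k)$ is generated by the hyperbolic form $h$. So $\pi_{n-1,n+1}(V')(k)=\Z/12\cdot\nu$, and $\pi_{n-1,n}(V')(k)$ is an extension of $\Z h$ by $(k^\times/12)\cdot\nu$. Writing $\theta=c\nu$ gives \eqref{eq:G} with $m=\gcd(12,c)$ and $C=\Z$.

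Suppose that $n$ is even. Then the fundamental class of $X_n$ lifts to $V'$ over $\Q$. This splits \eqref{eq:Vprime} compatibly with the action of $K^{MW}_*(k)$:
\[
\pi_{n-1,n+1}(V')(k)=\Z/24\oplus W(k),\qquad
\pi_{n-1,n}(V')(k)=k^\times/24\oplus\Z/2\oplus GW(k).
\]
The image of $\theta$ in $X_n$ is the value of $d_{n,0}$ on the fundamental class, so $\theta=(c\nu,\eta)$ for an integer $c$. The map $\eta:GW(k)\to W(k)$ is onto with kernel $\Z h$, and $h\nu=2\nu$. The map $\eta:K^{MW}_1(k)\to GW(k)$ has image the ideal of forms of rank zero, and its kernel maps onto the squares in $k^\times$. This gives \eqref{eq:G} with $m=\gcd(24,2c)$ and $C=\Z/2\oplus\Z$.

Finally, use $V\to BSL_{n-2}\to BSL_{n+1}$. For $2\leq i\leq n$ the sheaf $\pi^{\A^1}_i(BSL_{n+1})$ is $\mathbf K^Q_i$. Its $w$-fold contraction is $\Z$ for $w=i$ and zero for $w>i$ \cite{AF14}. We obtain $G_{n+1}\cong\pi_{n-1,n+1}(BSL_{n-2})(k)$ and an exact sequence
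\[
\Z\longrightarrow G_n\longrightarrow\Vect^o_{n-2}(Q_{2n-1,k})\longrightarrow0 .
\]
The first map is defined over $\Q$, so the composite $\Z\to C$ does not depend on $k$. Take $k=\C$, so that $G_n=C$. Theorems A and B identify $\Z/m$ with $\pi_{2n-1}(SU(n-2))$, and the cokernel of $\Z\to C$ with $\pi_{2n-2}(SU(n-2))$. This cokernel is finite, so $\Z\to C$ is injective. Dividing \eqref{eq:G} by $\Z$ gives the required sequence for every $k$.
\end{proof}

Kervaire \cite{Ker60} computed $\pi_{2n-2}(SU(n-2))$, which is the right-hand group in Theorem C. Matsunaga \cite{Mat61} showed that $\pi_{2r+3}(U(r))$ has order $\gcd(24,r)$ for even $r$ and $\gcd(24,r+3)/2$ for odd $r$. Setting $r=n-2$ completes the proof of Theorem C.

\begin{corollary}
For $n\geq5$, every oriented bundle of rank $n-2$ on $Q_{2n-1}$ over $\C$ is defined over $\Q$. Its forms over a field $k$ of characteristic zero are parametrized by $k^\times/m$. Complex realization classifies the oriented bundles of this rank over $\Q$ if and only if $n\equiv1$ or $9\pmod{12}$.
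\end{corollary}

\begin{proof}
The first two statements restate Theorem~\ref{thm:corank-two}. For the last, $\Q^\times/m$ vanishes only when $m=1$. This happens exactly when $n$ is odd and $(n+1)/2$ is prime to $6$.
\end{proof}

\end{document}
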